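\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathbb A}\newcommand{\Gm}{\mathbb G_m}\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}\newcommand{\NC}{\mathcal N}\newcommand{\QQ}{\mathcal Q}
\newcommand{\K}{\mathbf K}\newcommand{\KMW}{\mathbf K^{MW}}
\newcommand{\Pic}{\operatorname{Pic}}\newcommand{\End}{\operatorname{End}}
\newcommand{\GW}{\operatorname{GW}}\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\ch}{\operatorname{ch}}\newcommand{\tr}{\operatorname{tr}}
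\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\title{Algebraic vector bundles on linear algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the linear algebraic groups that satisfy the
Quillen--Suslin theorem. Over an algebraically closed field of
characteristic different from two, all vector bundles on a connected
group are trivial exactly when its reductive quotient is a torus, has
derived group $SL_2$, or is $SL_3$. In particular, finitely generated
projective modules over $\C[SL_3]$ are free. Over a perfect field $k$
of characteristic different from two, rank-two bundles on $SL_3$ are
classified by $W(k)/\Z$, so nontrivial ones exist over $\Q$. On the
other simply connected groups we construct stably free bundles with
nonzero Euler class in Witt theory. For simple complex groups of rank
at least seven, these bundles are holomorphically trivial.
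\end{abstract}
\maketitle

\section{Introduction}
Quillen and Suslin proved that algebraic vector bundles on
$\mathbb G_a^n$ are trivial \cite{Quillen,Suslin}, and Swan obtained
the same result for $\Gm^n$ \cite{Swan}. Serre's problem for a
connected linear algebraic group $G$ asks whether all finitely
generated projective modules over the Hopf algebra $k[G]$ are free.
No equivariance is imposed on the modules.

The stable form of this problem is understood. If $G$ is split,
semisimple and simply connected, then $K_0(G)=\Z$
\cite{Marlin,Merkurjev}. Projective modules of rank greater than
$\dim G$ are therefore free, a fact used by Brown--Gordon--Stafford
for quantum groups at roots of unity \cite{BGS}.

Small ranks behave differently. Murthy proved that all vector bundles
on $SL_2$ are trivial, while Swan found a nontrivial rank-two bundle
on $SL_4(\C)$; see \cite[Theorems~1.2 and~1.3]{NT}. For the group in
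between, Nakamoto--Torii showed that every algebraic vector bundle on
$SL_3(\C)$ is topologically trivial \cite{NT}. To our knowledge,
algebraic triviality on $SL_3$ has remained open, as has the
classification of the groups with this property. We settle both
questions outside characteristic two.

\begin{maintheorem}\label{thm:groups}
Let $k$ be a perfect field of characteristic different from two. Let
$G$ be a smooth connected linear algebraic group whose reductive
quotient $\overline G=G/R_u(G)$ is split. All algebraic vector
bundles on $G$ are trivial if and only if one of the following holds:
\begin{enumerate}
\item $\overline G$ is a torus;
\item the derived group of $\overline G$ is $SL_2$;
\item $\overline G\cong SL_3$ and $k^\times=\pm k^{\times2}$.
\end{enumerate}
\end{maintheorem}

The splitting hypothesis and the condition on squares are automatic
over an algebraically closed field. Thus Serre's problem has a
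positive answer for $SL_3(\C)$ and a negative answer for $GL_3(\C)$.

To obtain the nontrivial bundles, let $G$ be simply connected with
$N$ positive roots. We collapse a torus torsor over a flag variety
onto one of its fibers. This produces a stably free bundle of rank
$N$ or $N-3$, whose Euler class is detected by iterated residues.
When $N$ is positive and even, $N$ is exactly the largest rank of a
nontrivial bundle (Corollary~\ref{cor:rank}). For simple complex
groups of rank at least seven, the bundles we construct are invisible
to topology (Corollary~\ref{cor:holomorphic}).

\subsection{Rank-two bundles on $SL_3$}
The arithmetic condition in Theorem~\ref{thm:groups} comes from a
classification of all bundles on $SL_3$. Equip $k^4$ with the
symplectic form
\[
 \omega(v,w)=v_1w_3-v_3w_1+v_2w_4-v_4w_2.
\]
The null-correlation bundle $\NC$ on $\A^4\setminus0$ has fiber
$v^\perp/kv$ at $v$. A two-by-two block of an invertible
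three-by-three matrix is never zero. For $a\in k^\times$ we can
therefore put
\[
 b_a:SL_3\longrightarrow\A^4\setminus0,\quad
 g\longmapsto(ag_{11},g_{21},g_{12},g_{22}),
 \qquad E_a=b_a^*\NC.
\]

\begin{maintheorem}\label{thm:SL3}
Let $k$ be a perfect field of characteristic different from two.
Vector bundles on $SL_3$ of rank other than two are trivial, and
there is a bijection
\[
 \Vect_2(SL_3)\simeq W(k)/\Z\la1\ra
\]
sending the trivial bundle to zero and $E_a$ to $\pm\la a\ra$.
The bundle $E_a$ is trivial if and only if $a\in\pm k^{\times2}$.
\end{maintheorem}

Consequently $SL_3$ has only trivial bundles over $\C$, over $\R$,
and over $\F_q$ for $q\equiv3\pmod4$. It has exactly one nontrivial
bundle over $\F_q$ for $q\equiv1\pmod4$, and infinitely many over $\Q$.

\subsection{Obstruction calculations and earlier work}
We use Morel's obstruction theory \cite{Morel}, affine
representability \cite{AHW}, and the low-degree homotopy sheaves of
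$BSL_r$ computed by Asok--Fasel \cite{AFspheres,AFthreefolds}. The
comparison of $SL_2$ with $Sp_4$ is taken from \cite{AFthreefolds}.
Morel--Sawant use the Bruhat decomposition to compute cohomology with
strictly $\A^1$-invariant coefficients \cite{MS}. Liu--Liu deduce
triviality of bundles on cluster varieties from vanishing of such
cohomology, and also recover Murthy's theorem in this way \cite{LL}.
We use their argument for $SL_2$ and their criterion for freeness in
large rank.

On $SL_3$, however, the relevant cohomology does not vanish. The
Euler class of every rank-two bundle is zero, but a secondary group
$W(k)$ remains. Its indeterminacy is determined here by an explicit
Lagrangian subbundle. For the other groups, we rely on the Witt
groups of punctured vector bundles, computed by Balmer--Gille and
Ananyevskiy \cite{BG,Ananyevskiy}.

Section~\ref{sec:cohomology} computes the cohomology of $SL_3$, and
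Section~\ref{sec:SL3} proves Theorem~\ref{thm:SL3}.
Section~\ref{sec:euler} constructs the bundles on the other groups.
Theorem~\ref{thm:groups} is proved in Section~\ref{sec:classification}.
Appendix~\ref{app:torsors} supplies an injectivity statement needed
when $N$ is odd.

\subsection{Conventions}
The field $k$ is always perfect and $\operatorname{char}k\ne2$.
Cohomology is Nisnevich cohomology. The notations $[-,-]$ and $\pi_i$
refer to $\A^1$-homotopy theory. An orientation of a bundle is a
trivialization of its determinant, and $E^\circ$ is the complement of
the zero section of $E$. We identify $K^{MW}_{-1}(k)$ with $W(k)$ by
$\eta\mapsto1$. Conventions for residues and Thom classes change our
classes only by $\pm\la\pm1\ra$. This is a sign in $W(k)$, and no
argument depends on it.

\section{The cohomology of $SL_3$}\label{sec:cohomology}
\subsection{Purity and obstruction theory}
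Let $M$ be a strictly $\A^1$-invariant sheaf, and write $M_{-c}$ for
its $c$-fold contraction. If $Z\subset Y$ is a smooth pair of
codimension $c$ with oriented normal bundle, the Rost--Schmid complex
gives an isomorphism
\begin{equation}\label{eq:purity}
 H^q_Z(Y,M)\cong H^{q-c}(Z,M_{-c}),
\end{equation}
natural in $M$ \cite[Chapter~5]{Morel}. Rescaling the orientation by
a unit $u$ multiplies it by $\la u\ra$. Contraction is exact. It
lowers by one the index of the Milnor--Witt, Milnor and Quillen
sheaves $\KMW_i$, $\K^M_i$ and $\K^Q_i$, and the last two vanish for
$i<0$ \cite[Section~2]{AFspheres}. By \eqref{eq:purity} and homotopy
invariance, a split torus has no higher cohomology with coefficients
in $M$.

For smooth affine $Y$, the set $[Y,BSL_r]$ classifies oriented
bundles of rank $r$, and each element of $[Y,\A^m\setminus0]$ is
represented by a morphism \cite[Sections~3.3 and~4.2]{AHW}. The space
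$BSL_r$ is simply connected, so its Postnikov tower consists of
principal fibrations. The tower converges on maps from $Y$, since $Y$
has finite dimension. We obtain the usual criterion:
\begin{equation}\label{eq:criterion}
 \begin{gathered}
 \text{if $\Pic(Y)=0$ and $H^i(Y,\pi_iBSL_r)=0$ for all $i\ge2$,}\\
 \text{then all bundles of rank $r$ on $Y$ are trivial.}
 \end{gathered}
\end{equation}

\subsection{The first two columns}
Put $X=SL_3$ and $S=\A^3\setminus0$. The only nonzero cohomology
groups of $S$ are $H^0(S,M)=M(k)$ and $H^2(S,M)=M_{-3}(k)$.
Consider the rank-two bundle
\[
 V=\{(x,y)\in S\times\A^3:x\cdot y=0\}\longrightarrow S,
\]
with orientation $\theta$ defined by $y\times y'=\theta(y,y')x$.
Where $x_3\ne0$, the functions $y_1,y_2$ are fiber coordinates and
$\theta=x_3^{-1}dy_1\wedge dy_2$.

Let $x,z$ be the first two columns of $g\in X$. Forgetting the third
column is an affine plane bundle over the space of independent pairs.
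The map
\[
 q:S\times\A^3\longrightarrow V,\qquad (x,z)\longmapsto(x,x\times z)
\]
is an affine line bundle. Together they give an $\A^1$-equivalence
$p:X\to V^\circ$.

Let $L=\{x_1=x_2=0\}\subset S$, framed by $(x_1,x_2)$, and let
$\lambda\in H^2(S,\KMW_2)=W(k)$ be the push-forward of $\la x_3\ra$
from $L$. The residue of $\la x_3\ra=1+\eta[x_3]$ at the origin is
$\eta$, so $\lambda=\pm1$. The section $y=(-x_2,x_1,0)$ of $V$
vanishes transversally along $L$, where it pulls $\theta$ back to
$x_3^{-1}dx_1\wedge dx_2$. Hence
\begin{equation}\label{eq:eulerV}
 e(V)=\pm\lambda=\pm1\in W(k).
\end{equation}

\begin{proposition}\label{prop:cohomology}
For every strictly $\A^1$-invariant sheaf $M$, we have
$H^0(X,M)=M(k)$ and $H^i(X,M)=0$ for $i>3$. There are a natural
isomorphism
\[
 H^3(X,M)\cong H^2(S,M_{-2})=M_{-5}(k)
\]
and an exact sequence
\[
 0\to H^1(X,M)\to M_{-2}(k)\to M_{-3}(k)\to H^2(X,M)\to0.
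\]
In particular, $\OO(X)^\times=k^\times$ and $\Pic(X)=0$. Moreover,
$H^1(X,\KMW_2)\cong\Z$ and $H^2(X,\KMW_2)=0$.
\end{proposition}
\begin{proof}
Localization along the zero section of $V$ gives the exact sequence
\[
 \cdots\to H^{i-2}(S,M_{-2})\to H^i(S,M)\to H^i(X,M)
 \to H^{i-1}(S,M_{-2})\to\cdots.
\]
Inserting the cohomology of $S$ proves the general assertions. The
choice $M=\K^M_1$ gives the units and the Picard group. For
$M=\KMW_2$, the map $M_{-2}(k)\to M_{-3}(k)$ is multiplication by
$e(V)$. By \eqref{eq:eulerV}, it is the projection $\GW(k)\to W(k)$
up to sign. This projection is surjective, and its kernel is freely
generated by the hyperbolic plane.
\end{proof}

\subsection{Degrees of unimodular rows}
Let $\xi\in H^3(\A^4\setminus0,\KMW_4)$ be the class whose boundary
is the Thom class $\tau$ of the origin. For $f:X\to\A^4\setminus0$,
define
\[
 \deg f=f^*\xi\in H^3(X,\KMW_4)\cong H^2(S,\KMW_2)=W(k).
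\]
For $A\in GL_4(k)$ we have $\deg(Af)=\la\det A\ra\deg f$.

\begin{lemma}\label{lem:block}
We have $\deg b_a=\pm\la a\ra$.
\end{lemma}
\begin{proof}
It suffices to treat $a=1$. The map $b_1=(x_1,x_2,z_1,z_2)$ is
defined on all of $S\times\A^3$. Let $Z\cong S\times\A^1$ be the
inverse image under $q$ of the zero section. The zero scheme $C$ of
$b_1$ is smooth of codimension four, and is the inverse image of $L$
in $Z$. By naturality of the boundary map, $\deg b_1$ is the image of
$b_1^*\tau$ in
\[
 H^4_Z(S\times\A^3,\KMW_4)\cong H^2(Z,\KMW_2)\cong H^2(S,\KMW_2).
\]
Now $b_1^*\tau$ is the class of $C$ framed by $(x_1,x_2,z_1,z_2)$.
Since $y_1=x_2z_3-x_3z_2$ and $y_2=x_3z_1-x_1z_3$, along $C$ we have
\[
 dx_1\wedge dx_2\wedge q^*\theta
 =x_3\,dx_1\wedge dx_2\wedge dz_1\wedge dz_2.
\]
The image is therefore $\pm\lambda=\pm1$.
\end{proof}

The next lemma is what makes the degree well defined only modulo $\Z$
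as an invariant of the bundle.

\begin{lemma}\label{lem:lagrangian}
There is a morphism $f_0:X\to\A^4\setminus0$ of degree $\pm1$ such
that $f_0^*\NC$ is trivial as an oriented bundle.
\end{lemma}
\begin{proof}
Define a map of bundles $j:V\to\OO_S^4$ by
\[
 j(x,y)=(x_1y_3,x_2y_3,y_1,y_2).
\]
If $j(x,y)=0$, then $y_1=y_2=0$, and $x\cdot y=0$ gives $x_3y_3=0$.
Thus $y_3x=0$, and so $y=0$. This shows that $j$ is injective on
fibers. For $y,y'\in V_x$,
\[
 \omega(jy,jy')=y_3(x_1y'_1+x_2y'_2)-y'_3(x_1y_1+x_2y_2)
 =-x_3y_3y'_3+x_3y'_3y_3=0.
\]
Hence $j(V)$ is a Lagrangian subbundle. Regard $j$ also as a morphism
$V\to\A^4$, and put $f_0=jp$. The quotient of $j(V)$ by the line
spanned by $f_0$ is a line subbundle of $f_0^*\NC$. It is trivial
because $\Pic(X)=0$. A nowhere vanishing section of an oriented
rank-two bundle on an affine variety extends to an oriented basis,
so $f_0^*\NC$ is trivial.

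To compute the degree, put $V'=\OO_S^4/j(V)$, with the quotient
orientation. After passing to an affine bundle over $S$, we may split
$\OO_S^4=V\oplus V'$. Multiplicativity of Thom classes then shows that
$j^*\tau\in H^4_S(V,\KMW_4)$ is $e(V')$ times the Thom class of $V$.
Thus $\deg f_0=\pm e(V')$. The forms $\omega$ and $\theta$ give
isomorphisms $V'\cong V^\vee\cong V$. These are defined over $\Z$,
and the only units on $\A^3_{\Z}\setminus0$ are $\pm1$. They therefore
preserve orientations up to sign, and \eqref{eq:eulerV} gives
$\deg f_0=\pm1$.
\end{proof}

\section{Vector bundles on $SL_3$}\label{sec:SL3}
We retain the notation $X=SL_3$, and first dispose of the ranks other
than two.

\begin{proposition}\label{prop:otherranks}
Every vector bundle on $X$ of rank $r\ne2$ is trivial.
\end{proposition}
\begin{proof}
Since $\Pic(X)=0$, we may assume $r\ge3$. By
\cite[Theorems~3.2 and~3.14]{AFspheres}, we have $\pi_2BSL_r=\K^Q_2$
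and an exact sequence
\[
 \K^M_4\longrightarrow\pi_3BSL_r\longrightarrow\K^Q_3\longrightarrow0,
\]
whose first map is zero for $r\ge4$. It follows that
$(\pi_2BSL_r)_{-3}=0$ and $(\pi_3BSL_r)_{-5}=0$.
Proposition~\ref{prop:cohomology} now verifies the hypotheses of
\eqref{eq:criterion}.
\end{proof}

In rank two we have $\pi_2BSL_2=\KMW_2$. Put $\Pi=\pi_3BSL_2$, and let
$\nu:\A^4\setminus0\to BSL_2$ classify $\NC$. Under the equivalence
$Sp_4/Sp_2\simeq\A^4\setminus0$, the map $\nu$ is the fiber of
$BSp_2\to BSp_4$. We use $\xi$ to identify $\pi_3(\A^4\setminus0)$
with $\KMW_4$.

\begin{lemma}\label{lem:secondary}
The map $\nu_*:H^3(X,\KMW_4)\to H^3(X,\Pi)$ is an isomorphism.
\end{lemma}
\begin{proof}
The fiber sequence gives an exact sequence
\[
 \K^{Sp}_4\longrightarrow\KMW_4\xrightarrow{\ \nu_*\ }\Pi
 \longrightarrow\K^{Sp}_3\longrightarrow0,
\]
where $\K^{Sp}_i=\mathbf{GW}^2_i$ is the symplectic $K$-theory sheaf
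\cite[Section~3]{AFthreefolds}. By \cite[Section~4]{AFthreefolds},
we have $(\mathbf{GW}^j_i)_{-1}=\mathbf{GW}^{j-1}_{i-1}$, and
$\mathbf{GW}^j_i(k)=W^{j-i}(k)$ for $i<0$. The shifted Witt groups of
a field vanish in degrees not divisible by four. Hence
\[
 (\K^{Sp}_4)_{-5}(k)=W^{-2}(k)=0,\qquad
 (\K^{Sp}_3)_{-5}(k)=W^{-1}(k)=0.
\]
The functor $M\mapsto H^3(X,M)=M_{-5}(k)$ is exact, and the lemma
follows.
\end{proof}

\begin{theorem}\label{thm:ranktwo}
Every rank-two bundle on $X$ is isomorphic to $f^*\NC$ for a morphism
$f:X\to\A^4\setminus0$, and every element of $W(k)$ is the degree of
such a morphism. The bundles $f^*\NC$ and $f'^*\NC$ are isomorphic if
and only if $\deg f-\deg f'\in\Z\la1\ra$.
\end{theorem}
\begin{proof}
We first classify oriented bundles. Since $X$ has no cohomology above
degree three, maps from $X$ to a simply connected space are classified
by maps to its third Postnikov truncation. As $\A^4\setminus0$ is
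$2$-connected, the degree is a bijection
$[X,\A^4\setminus0]\to W(k)$, and all these classes are represented
by morphisms.

The third truncation of $BSL_2$ is the fiber of a map
$K(\KMW_2,2)\to K(\Pi,4)$. Take mapping spaces from $X$. The space of
maps to $K(\KMW_2,2)$ is connected, by
Proposition~\ref{prop:cohomology}. The exact homotopy sequence
therefore identifies $[X,BSL_2]$ with the cokernel of the homomorphism
on fundamental groups
\[
 \delta:\Z\cong H^1(X,\KMW_2)\longrightarrow H^3(X,\Pi).
\]
By naturality of the Postnikov tower, $f^*\NC$ corresponds to the
class of $\nu_*(\deg f)$. Lemma~\ref{lem:secondary} now gives an
element $m\in W(k)$ and a bijection
\[
 [X,BSL_2]\simeq W(k)/\Z m,\qquad f^*\NC\longmapsto\deg f.
\]

We next identify the subgroup $\Z m$. Lemma~\ref{lem:lagrangian}
shows that $\la1\ra=nm$ for an integer $n$. If $k$ has an ordering,
taking signatures gives $n=\pm1$. Otherwise $\la1\ra$ has finite
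additive order, and this order annihilates $m$. The group $\Z m$ then
contains $\Z\la1\ra$ and has no more elements. In both cases
$\Z m=\Z\la1\ra$.

Finally, we forget orientations. Every bundle is orientable, and two
orientations differ by a constant $u\in k^\times$. The matrix
$A=\operatorname{diag}(u,u,1,1)$ multiplies $\omega$ by $u$. Thus
$(f^*\NC,u\omega)\cong((Af)^*\NC,\omega)$. Since
$\deg(Af)=\la u^2\ra\deg f=\deg f$, changing the orientation does not
change the oriented isomorphism class.
\end{proof}

By Lemma~\ref{lem:block}, the bundle $E_a$ is trivial exactly when
$\la a\ra\in\Z\la1\ra$. Comparing discriminants shows that this is
equivalent to $a\in\pm k^{\times2}$. This proves
Theorem~\ref{thm:SL3}. The nontrivial bundles are indecomposable,
since $\Pic(X)=0$, and become trivial after adding one trivial line
bundle.

\section{Euler classes on torus torsors}\label{sec:euler}
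\subsection{Collapse onto a fiber}
Let $F$ be a smooth connected projective variety of even dimension
$n>0$, with a rational point. Let $Y\to F$ be a torsor under $\Gm^s$,
where $s\ge1$. The fiber over the rational point is a torus
$\iota:T\hookrightarrow Y$, with coordinates $t_1,\ldots,t_s$ and
trivial normal bundle. Homotopy purity and the Hopf map
$\eta:\PP^1\wedge\Gm\to\PP^1$ define an $\A^1$-homotopy class
\begin{equation}\label{eq:collapse}
 \begin{split}
 c:Y&\longrightarrow Y/(Y\setminus T)\simeq(\PP^1)^{\wedge n}\wedge T_+
 \longrightarrow(\PP^1)^{\wedge n}\wedge\Gm^{\wedge s}\\
 &\xrightarrow{\ \eta^{s-1}\ }(\PP^1)^{\wedge n}\wedge\Gm
 \simeq\A^{n+1}\setminus0.
 \end{split}
\end{equation}
This construction commutes with extension of the ground field. Let
$\QQ$ be the oriented rank-$n$ bundle on $\A^{n+1}\setminus0$ with
fiber $k^{n+1}/kv$ at $v$.

To detect $c$, we pass to an algebraically closed field and use
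Balmer's four-periodic Witt groups $W^i$. They are then vector spaces
over $W(k)=\Z/2$, so signs can be ignored. We need the following facts.
\begin{enumerate}
\item[(W1)] The groups $W^*$ form a representable ring cohomology
theory on which $\eta$ acts invertibly. Koszul complexes give Thom
classes, Euler classes and Gysin sequences for oriented bundles
\cite{Hornbostel,Nenashev,Ananyevskiy}.
\item[(W2)] Let $E$ be an oriented bundle of odd rank at least three
on a smooth variety $Z$. Then $W^*(E^\circ)$ is free over $W^*(Z)$ on
$1$ and the Euler class of the tautological quotient $E/\OO$
\cite[Section~7]{Ananyevskiy}. For $Z$ a point, see also \cite{BG}.
\item[(W3)] For smooth $Z$, put $W_j(Z)=W^{\dim Z-j}(Z,\omega_Z)$.
These groups are covariant for proper morphisms \cite{CH}. For a
smooth closed subvariety $Z'\subset Z$, push-forward identifies
$W_j(Z')$ with the group of $Z$ with supports in $Z'$ \cite{Gille}.
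Localization therefore gives boundary maps
$W_j(Z\setminus Z')\to W_{j-1}(Z')$.
\end{enumerate}
The boundary maps in (W3) commute with push-forward along closed
immersions. Indeed, push-forward is induced by a duality-preserving
functor compatible with supports and with restriction to open subsets.

\begin{proposition}\label{prop:collapse}
If $k$ is algebraically closed and $\omega_Y$ is trivial, then
$c^*e(\QQ)\ne0$ in $W^n(Y)$.
\end{proposition}
\begin{proof}
We begin by identifying the class. By (W2), $e(\QQ)$ generates the
reduced group $\widetilde W^n(\A^{n+1}\setminus0)=\Z/2$. By (W1), its
pullback along $\eta^{s-1}$ is again a generator. The ring $W^0(T)$ is
the group algebra over $\Z/2$ of the group $(\Z/2)^s$ generated by the
$\la t_i\ra$. Its subgroup $\widetilde W^0(\Gm^{\wedge s})$ is
generated by $\sigma_s$, where
\[
 \sigma_i=(1+\la t_1\ra)\cdots(1+\la t_i\ra),\qquad \sigma_0=1.
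\]
We have $\la u\ra\sigma_s=\sigma_s$ for every unit $u$ on $T$, so the
choices of framing and of trivializations of $\omega_T$ and $\omega_Y$
are immaterial. It follows that
\[
 c^*e(\QQ)=\iota_*\sigma_s\in W^n(Y)=W_s(Y).
\]

We now take residues. Write $Y$ as the fiber product over $F$ of
$L_1^\circ,\ldots,L_s^\circ$, for line bundles $L_i$. Let $Y_i$ be the
fiber product of the first $i$ factors, with $Y_0=F$, and let
$\iota_i:T_i\hookrightarrow Y_i$ be its fiber over the chosen point.
Since $Y_i$ is the complement of the zero section of a line bundle on
$Y_{i-1}$, there is a boundary map
\[
 \partial_i:W_i(Y_i)\longrightarrow W_{i-1}(Y_{i-1}).
\]
It is compatible with the corresponding map
$W_i(T_i)\to W_{i-1}(T_{i-1})$. When the canonical bundles are
trivialized by the coordinates, the latter map is the residue
$\alpha+\beta\la t_i\ra\mapsto\beta$, which sends $\sigma_i$ to
$\sigma_{i-1}$. Hence
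\[
 \partial_1\cdots\partial_s(\iota_*\sigma_s)=(\iota_0)_*1\in W_0(F).
\]
The push-forward of this class along $F\to\operatorname{Spec}k$ is
$1\in W(k)$. Thus $\iota_*\sigma_s\ne0$.
\end{proof}

\subsection{Simply connected groups}
We return to an arbitrary perfect field of characteristic different
from two.

\begin{theorem}\label{thm:nontrivial}
Let $G$ be split, semisimple and simply connected, with $N$ positive
roots. Suppose that either $N$ is positive and even, or $G$ is simple
and $N>3$ is odd. Put $n=N$ in the first case and $n=N-3$ in the
second. There is a bundle $E$ of rank $n$ on $G$ such that
$E\oplus\OO_G\cong\OO_G^{n+1}$ and $E_{\bar k}$ has no nowhere
vanishing section.
\end{theorem}
\begin{proof}
We choose a parabolic subgroup $P$, with unipotent radical $U$, and
write $H$ for the derived group of a Levi factor. In the first case
$P$ is a Borel subgroup and $H=1$. In the second case, $G$ has type
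$A_m$ with $m\ge5$, type $B_m$ or $C_m$ with $m\ge3$, or type $E_7$.
Each of these diagrams has a proper subdiagram of type $A_2$, so we
can choose $P\ne G$ with $H\cong SL_3$.

Put $F=G/P$ and $Y=G/HU$. Then $\dim F=n$ is positive and even, and
$Y\to F$ is a torsor under a split torus of rank
\begin{equation}\label{eq:s}
 s=\operatorname{rank}G-\operatorname{rank}H\ge1.
\end{equation}
The group $HU$ has no nontrivial characters, so $\omega_Y$ is trivial.
Since $G$ is affine, the composite of $G\to Y$ with the class $c$ of
\eqref{eq:collapse} is represented by a morphism
$f:G\to\A^{n+1}\setminus0$. Put $E=f^*\QQ$. Its defining exact
sequence splits, giving $E\oplus\OO_G\cong\OO_G^{n+1}$.

For the last assertion we may assume $k=\bar k$. The map $G/H\to Y$ is
Zariski locally trivial with affine space fibers, so it induces an
isomorphism on Witt groups. The map $W^*(G/H)\to W^*(G)$ is injective:
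this is clear for $H=1$, and is Proposition~\ref{prop:injective} for
$H=SL_3$. Proposition~\ref{prop:collapse} therefore gives $e(E)\ne0$.
A bundle with a nowhere vanishing section has zero Euler class.
\end{proof}

\section{The classification of groups}\label{sec:classification}
\begin{proof}[Proof of Theorem~\ref{thm:groups}]
We first reduce to a product. Over a perfect field the unipotent
radical is split, so $G\cong\overline G\times\A^m$ as a variety.
Bundles on this product are extended from $\overline G$ \cite{Lindel},
and we may assume that $G$ is reductive. Let $G'$ be its derived
group. A maximal torus of $G'$ has a complement $T$ in a split maximal
torus of $G$. Multiplication gives an isomorphism of varieties
$G'\times T\cong G$. A nontrivial bundle on one factor of such a
product remains nontrivial after pullback.

If $G'=1$, Swan's theorem applies \cite{Swan}. If $G'=SL_2$, we argue
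as in \cite[Section~1]{LL}. The variety $G$ is $\A^1$-equivalent to
$(\A^2\setminus0)\times T$. Purity gives
$H^i(G,M)=H^{i-1}(T,M_{-2})$ for $i\ge1$. This vanishes for $i\ge2$,
and also for $i=1$ and $M=\K^M_1$. All bundles are trivial by
\eqref{eq:criterion}.

Suppose $G'=SL_3$. If $T=1$, the assertion follows from
Theorem~\ref{thm:SL3}, because $W(k)$ is generated by the forms
$\la a\ra$. Otherwise let $t$ be one of the coordinates of $T$. The
formula for $b_t$ defines a bundle $E_t$ on $SL_3\times\Gm$. Let $K$
be the perfect closure of $k(t)$. The $t$-adic valuation shows that
$t\notin\pm K^{\times2}$. Hence $E_t$ is nontrivial over $K$, and
therefore on $SL_3\times\Gm$.

In every remaining case we find a nontrivial bundle on $G'$. If $G'$
is not simply connected, its Picard group is the character group of
the kernel of its simply connected cover \cite{FI}, and is nonzero.
If $G'$ is simply connected and simple, its number of positive roots
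is neither one nor three, so Theorem~\ref{thm:nontrivial} applies.
Otherwise $G'$ has two simple direct factors $G_1$ and $G_2$. One of
$G_1$, $G_2$ and $G_1\times G_2$ has an even number of positive roots,
and the same theorem applies to that group.
\end{proof}

\subsection{Further consequences}
The bundles of Theorem~\ref{thm:nontrivial} have the largest possible
rank when $N$ is even, and come within three of it when $N$ is odd.

\begin{corollary}\label{cor:rank}
Let $G$ be split, semisimple and simply connected, with $N>0$ positive
roots. All bundles on $G$ of rank greater than $N$ are trivial. If $N$
is even, there is a nontrivial bundle of rank $N$.
\end{corollary}
\begin{proof}
Each Bruhat cell is the product of a split torus and an affine space,
and has codimension at most $N$. Its normal bundle is orientable.
Thus \eqref{eq:purity} gives $H^i(G,M)=0$ for $i>N$ and all strictly
$\A^1$-invariant $M$, as in \cite{MS}. We also have $K_0(G)=\Z$
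\cite{Merkurjev}. On a smooth affine variety with these two
properties, all bundles of rank greater than $N$ are trivial
\cite[Proposition~4.1]{LL}. The last assertion is
Theorem~\ref{thm:nontrivial}.
\end{proof}

\begin{corollary}\label{cor:holomorphic}
Every simple simply connected complex group of rank at least seven
carries a nontrivial algebraic vector bundle that is holomorphically
trivial.
\end{corollary}
\begin{proof}
Take the bundle $E$ of Theorem~\ref{thm:nontrivial}. By \eqref{eq:s}
we have $s\ge5$. The complex realization of \eqref{eq:collapse}
therefore factors through $\eta^4:S^{2n+5}\to S^{2n+1}$. This map is
null, since $n\ge4$ and the fourth stable stem is zero. Thus $E$ is
topologically trivial. As $G(\C)$ is Stein, it is holomorphically
trivial by Grauert's theorem \cite{Grauert}.
\end{proof}

\appendix
\section{Witt groups of $SL_3$-torsors}\label{app:torsors}
In this appendix $k$ is algebraically closed. For a bundle $E$ on $Z$,
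we write $[\End E]\in W^0(Z)$ for the class of the form
$(A,B)\mapsto\tr(AB)$. We repeatedly use that an orthogonal bundle $R$
with a totally isotropic subbundle $I$ has the same Witt class as
$I^\perp/I$.

\begin{lemma}\label{lem:frames}
Let $E$ be an oriented rank-three bundle on a smooth variety $Z$, and
let $\mathcal P\to Z$ be its bundle of oriented frames. If
$[\End E]=1$, then $W^*(Z)\to W^*(\mathcal P)$ is injective.
\end{lemma}
\begin{proof}
On $E^\circ$ there is an exact sequence $0\to\OO\to E\to D\to0$, with
$D$ oriented of rank two. Put $e=e(D)$. By (W2),
\[
 W^*(E^\circ)=W^*(Z)\oplus W^*(Z)e.
\]
The map $\mathcal P\to D^\circ$ sending a frame $(v_1,v_2,v_3)$ to
$(v_1,v_2\bmod v_1)$ is Zariski locally trivial with affine space
fibers. The Gysin sequence of $D$ shows that the kernel of
$W^*(E^\circ)\to W^*(\mathcal P)$ is the ideal generated by $e$. If
$e^2=0$, this ideal is $W^*(Z)e$, which meets $W^*(Z)$ trivially.

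It remains to prove $e^2=0$. The class $e$ is represented by the Koszul
complex $\Lambda^2D^\vee\to D^\vee\to\OO$ with zero differentials. Its
outer terms form a hyperbolic summand, so $e\in W^2(E^\circ)$ is the
class of the symplectic bundle $D^\vee\cong D$. Hence
$e^2=[D\otimes D]$. Under $D\otimes D\cong\End D$, the product form
agrees with the trace form up to a sign on each of the two orthogonal
summands of scalar and traceless endomorphisms. Since $-1$ is a
square, $e^2=[\End D]$.

The subbundle $I=\mathcal Hom(D,\OO)$ of $\End E$ is totally isotropic.
Its orthogonal consists of the endomorphisms preserving $\OO$, and
$I^\perp/I=\End\OO\perp\End D$. Therefore $[\End D]=[\End E]-1=0$.
\end{proof}

We verify the hypothesis using the adjoint representation. The
reduction to irreducible representations below is the d\'evissage of
Quebbemann--Scharlau--Schulte \cite{QSS}. We give the argument, since
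representations need not be semisimple in positive characteristic.

\begin{proposition}\label{prop:injective}
Let $G$ be simple and simply connected of type $A$, $B$, $C$ or $E_7$.
Let $H\cong SL_3$ be the derived group of a Levi subgroup. Then
$W^*(G/H)\to W^*(G)$ is injective.
\end{proposition}
\begin{proof}
The Lie algebra $\mathfrak g$ has a $G$-invariant symmetric form that
pairs $\mathfrak g_\alpha$ nontrivially with $\mathfrak g_{-\alpha}$
for every root $\alpha$. In the classical types, take the trace form
of the standard representation. In type $E_7$, divide the Killing form
of the Chevalley lattice by $36$; the resulting form is integral and
takes the value $\pm1$ on opposite root vectors. The quotient
$\mathfrak v$ of $\mathfrak g$ by the radical is an orthogonal
representation of $G$. Its nonzero weights are the roots, each with
multiplicity one.

Let $\mathfrak u$ be the nilradical of a parabolic subalgebra with the
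given Levi factor. The orthogonal representation
$R=\mathfrak v\perp\mathfrak{gl}_3$ of $H$ has character
\[
 \ch R=2\ch\mathfrak{gl}_3+\ch\mathfrak u+\ch\mathfrak u^\vee+d
\]
for an integer $d$. Consequently every nontrivial self-dual
irreducible representation occurs an even number of times as a
composition factor of $R$.

Choose a maximal totally isotropic subrepresentation $I\subset R$, and
put $R'=I^\perp/I$. By maximality, every irreducible subrepresentation
of $R'$ is nondegenerate and splits off orthogonally. Thus $R'$ is an
orthogonal sum of self-dual irreducible representations. No two
summands are isomorphic. Indeed, their forms would be proportional by
Schur's lemma, and the graph of a suitably scaled isomorphism would be
totally isotropic. On the other hand,
$\ch R'=\ch R-\ch I-\ch I^\vee$, so each nontrivial summand has even
multiplicity. It follows that $H$ acts trivially on $R'$.

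Now pass to the associated orthogonal bundles on $G/H$. Those of $R$
and $R'$ have the same Witt class. The bundle of $R'$ is constant, and
so is that of $\mathfrak v$, because the action on $\mathfrak v$
extends to $G$. The bundle of $\mathfrak{gl}_3$ is $\End E$, where $E$
is associated with the standard representation of $H$. Hence
$[\End E]$ comes from $W(k)=\Z/2$. Its rank is odd, so it equals $1$.
The oriented frame bundle of $E$ is $G\to G/H$, and
Lemma~\ref{lem:frames} completes the proof.
\end{proof}

\end{document}
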